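\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{nota}[subsection]{Notation}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
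\DeclareMathOperator{\Diff}{Diff}

\title{The second homology of formal diffeomorphisms detects divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The real analytic germs of diffeomorphisms of the line at a fixed point form a subgroup of the group of formal diffeomorphisms. A problem attributed to Bott asks whether the inclusion induces an isomorphism on the homology of the underlying discrete groups. We answer this in the negative: in degree two the cokernel has the rank of the continuum. More precisely, we construct cycles of genus two whose homology classes determine the order of growth of their Taylor coefficients. As an application, there are smooth foliated interval bundles over surfaces which are not cobordant to real analytic ones.
\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}

The holonomy of a leaf in a cooriented foliation of codimension one is a representation into a group of germs of diffeomorphisms of $(\R,0)$. Cobordism of such data is governed by the homology of this group, viewed as a discrete group. Taylor expansion leads to the group
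\[
 G=\{\lambda z+a_2z^2+a_3z^3+\cdots\in\R[[z]] \mid \lambda>0\}
\]
of formal diffeomorphisms under composition. The real analytic germs form the subgroup $G^\omega$ of convergent series. The following question is attributed to Bott.\footnote{See \cite{DJS95} for background. We have not traced the original formulation. No proof below depends on this reference.}
\begin{quote}
\emph{Does the inclusion $G^\omega\to G$ induce an isomorphism on homology?}
\end{quote}
In degree one it does, since Koenigs' linearisation theorem identifies both abelianisations with $\R_{>0}$. In degree two, Dror Farjoun, Jekel and Suciu \cite{DJS95} proved that every finite jet quotient of $G$ has the same homology as $\R_{>0}$. Thus every degree two class of a finite jet group is represented by convergent series, and even by linear maps. For completions of free groups it is known that the inverse limit can have a large second homology \cite{Bou77,IM19}. An argument by size does not decide the present question, because $G^\omega$ and $G$ have the same cardinality. To our knowledge the question has remained open.

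We show that the answer is negative. Throughout, groups are discrete and homology has rational coefficients.
\medskip

\textbf{Theorem A} \emph{The cokernel of $H_2(G^\omega)\to H_2(G)$ has dimension $2^{\aleph_0}$ over $\Q$.}
\medskip

In particular, the map on integral homology is not surjective. The obstruction is the growth of Taylor coefficients. For a real number $\alpha\geq 2$ put
\[
 \cQ_\alpha=\Big\{\sum a_nz^n\in\R[[z]] \;\Big|\; \exists C>0\ \forall n\geq1:\ |a_n|\leq C^{n^\alpha}\Big\},
 \qquad G^\alpha=G\cap\cQ_\alpha .
\]
The sets $G^\alpha$ are subgroups (Corollary \ref{cor:group}). The smallest one, $G^2$, contains $G^\omega$ and all formal diffeomorphisms of Gevrey type.

Let $\ell(z)=2z$ and $[x,y]=xyx^{-1}y^{-1}$, and let $f,g\in G$ be tangent to the identity. By formal linearisation there is a unique $h\in G$ tangent to the identity with $h\ell h^{-1}=[g,f]\ell$. Equivalently,
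\begin{equation}\label{eq:surface}
 [f,g][h,\ell]=1 .
\end{equation}
This defines a representation of the fundamental group of a closed oriented surface of genus two. (Linearisation is used to construct representations of surface groups in \cite{CCGS20}.) Let $c(f,g)\in H_2(G)$ be the image of the fundamental class. We call $(f,g)$ \emph{generic} if the coefficients of $z^n$, $n\geq2$, in $f$ and $g$ are jointly algebraically independent over $\Q$.
\medskip

\textbf{Theorem B} \emph{Let $(f,g)$ be generic and $\alpha\geq2$. Then $c(f,g)$ lies in the image of $H_2(G^\alpha)\to H_2(G)$ if and only if $f,g\in G^\alpha$.}
\medskip

Hence the images of the $H_2(G^\alpha)$ increase strictly with $\alpha$. Explicit generic pairs are given in \eqref{eq:example}. The classes $c(f,g)$ can be realised smoothly, which gives the following.
\medskip

\textbf{Theorem C} \emph{Let $G^{\mathrm{sm}}$ be the group of orientation preserving $C^\infty$-germs of diffeomorphisms of $(\R,0)$. The maps}
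\[
 H_2(G^\omega)\to H_2(G^{\mathrm{sm}})\qquad\text{and}\qquad
 H_2(\Diff^\omega_+[0,1])\to H_2(\Diff^\infty_+[0,1])
\]
\emph{have cokernels of dimension $2^{\aleph_0}$.}
\medskip

So there is a smooth foliated interval bundle over a closed oriented surface, no non-zero multiple of which is cobordant, as such a bundle, to a real analytic one.

We now outline the proof of Theorem B. A homology between $c(f,g)$ and a cycle in $G^\alpha$ gives finitely many equations $y_i\circ y_j=y_k$. They involve $f$ and $g$, some elements of $G^\alpha$, and auxiliary series about which nothing is known.

First we show that the elements of $G^\alpha$ determine $f$ and $g$ infinitesimally, up to finitely many parameters (Section \ref{sec:rigid}). The idea is that a homology forces cup products to vanish. It follows Mumford's argument on zero-cycles \cite{Mum69} and uses the pairing behind Goldman's symplectic form \cite{Gol84}. Here vector fields have to be paired with quadratic differentials, so we need to compare ranks on these two modules. This is done in Section \ref{sec:rank}. The comparison is close in spirit to work on universal rank functions \cite{Jai21}, twisted $L^2$-Betti numbers \cite{BJ22} and asymptotics of rational representations \cite{GS24}, but it uses none of those results.

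Then we prove that an infinitesimally determined component of a solution lies in $\cQ_\alpha$, however fast the other components grow (Theorem \ref{thm:growth}). This is an analogue of Maillet's theorem for differential equations \cite{Mai03,Mal89} and of its $q$-difference version \cite{Zha98}. Our systems compose unknowns with each other and may be singular and underdetermined. We reduce them to non-singular systems by a form of deflation, a device known from polynomial equations \cite{LVZ06}.

\section{Preliminaries on operators and their symbols}

We first set up a division ring in which linearised composition equations can be solved.

\begin{nota}
For $n\in\Z$ let $\m^n=z^n\R[[z]]\subseteq\R((z))$. We write $[z^n]\varphi$ for a coefficient of a series $\varphi$ and $\ord\varphi$ for its $z$-adic order. Continuity refers to the $z$-adic topology. For $g\in G$ put $g^*\varphi=\varphi\circ g$. The subgroup $G_k=\{g\in G\mid g-z\in\m^{k+1}\}$ is normal, and $G/G_k$ is solvable.
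\end{nota}

\begin{setup}[Symbols]
Let $\cE$ be the ring of functions $n\mapsto\sum_i q_i(n)\lambda_i^n$ on $\Z$, where the sum is finite, the $q_i$ are real polynomials and $\lambda_i>0$. A non-zero $p\in\cE$ has a dominant term at each end of $\Z$. Hence it has finitely many zeros, and $C^{-|n|}\leq|p(n)|\leq C^{|n|}$ for some $C$ and all large $|n|$. So $\cE$ is a domain. Each element of its fraction field $\F$ is defined at almost all integers and grows at most exponentially.

Let $\D$ be the division ring of skew Laurent series
\[
 \sum_{j\geq j_0}z^jp_j(\theta),\qquad p_j\in\F,\qquad p(\theta)z=z\,p(\theta+1).
\]
We call its elements \emph{symbols}. The order of a symbol is the least $j$ with $p_j\neq0$, and $\A$ is the subring of symbols of order $\geq0$. A square matrix over $\A$ which is invertible modulo $z$ is invertible over $\A$. The rank of a matrix over $\D$ is denoted by $\rk$. Kernels consist of column vectors.
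\end{setup}

\begin{defn}
A continuous linear operator $T$ on $\R((z))$ is \emph{admissible} if
\begin{equation}\label{eq:symbol}
 Tz^n=\sum_{j\geq j_0}p_j(n)z^{n+j}
\end{equation}
for all $n\in\Z$, with $p_j\in\cE$. We identify $T$ with its symbol $\sum z^jp_j(\theta)$.
\end{defn}

The admissible operators form a subring of $\D$. It contains the multiplication operators, the derivative $\partial=z^{-1}\theta$ and, by the binomial formula, all $g^*$ with $g\in G$. Note that $g^*\in g'(0)^\theta+z\A$.

\begin{setup}[Symbols with denominators]\label{setup:tails}
For $n_0\in\Z$ let $\cR(n_0)$ be the ring of operators on $\m^{n_0}$ of the form \eqref{eq:symbol}, where $j_0=0$ and each $p_j$ is a quotient of elements of $\cE$ whose denominator has no zero $n\geq n_0$. Passing to symbols is an \emph{injective} ring homomorphism $\cR(n_0)\to\A$. By the geometric series, the matrices in $1+z\Mat_r(\cR(n_0))$ are invertible over $\cR(n_0)$.

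Call a symbol $P$ \emph{finite} if it involves finitely many powers of $z$. Writing its coefficients as fractions, we let $P$ act on $\R((z))$ by \eqref{eq:symbol}, with $p_j(n)=0$ where a denominator vanishes. Suppose that $T$ is admissible of order $\geq-\nu$ and that the product of symbols $PT$ lies in $\A$. If no denominator of $P$ has a zero $\geq n_0-\nu$, then the composite operator belongs to $\cR(n_0)$ and has symbol $PT$. The same holds for matrices.

Finally, if a matrix $X$ over $\D$ has trivial kernel, then truncating a left inverse gives a matrix $P$ of finite symbols with $PX\in1+z\Mat(\A)$.
\end{setup}

\begin{lem}\label{lem:lower}
Let $X$ be a matrix of admissible operators of order $\geq0$. There is a constant $C$ such that, for all integers $a<b$, the real linear map induced by $X$ on tuples in $\m^a/\m^b$ has rank at least $(b-a)\rk X-C$.
\end{lem}

\begin{proof}
Put $r=\rk X$ and choose matrices $P,Q$ over $\D$ with $PXQ=1_r$. Multiply by powers of $z$ on both sides and truncate. We obtain $d\geq0$ and matrices $P,Q$ of finite symbols in $\A$ with $PXQ\equiv z^d1_r$ modulo $z^{d+1}$. Thus for all but finitely many $n\in\Z$ the composite operator sends $z^ne_i$ to $z^{n+d}e_i$ plus terms of higher order. All three operators act on tuples in $\m^a/\m^b$. The images of the $z^ne_i$ with $n$ non-exceptional and $a\leq n<b-d$ are linearly independent there.
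\end{proof}

\section{Ranks on spaces of jets}\label{sec:rank}

For $s\in\Z$ the group $G$ acts on $\R((z))$ by the admissible operators
\[
 \pi_s(g)\varphi=(\varphi\circ g^{-1})\cdot\big((g^{-1})'\big)^s,
 \qquad \pi_s(g)\in g'(0)^{-\theta-s}+z\A .
\]
Let $V_s[a,b)$ be the resulting representation on $\m^a/\m^b$. It is triangular, and it is trivial on $G_k$ for $k\geq b-a$. If $M=\sum_gM_g\,g$ is a matrix over the group ring $\R[G]$ and $V$ is a finite-dimensional real representation, we write $\rk_VM$ for the rank of $\sum_gM_g\otimes V(g)$. The aim of this section is to show that the ranks on $V_s[a,b)$ are asymptotically independent of $s$.

\begin{setup}[An auxiliary ring]
Fix $k\geq2$. Put
\[
 \xi_l=z^{(k+1)l}\partial^l=z^{kl}\theta(\theta-1)\cdots(\theta-l+1),
 \qquad
 \cN=\Big\{\sum_{l\geq0}\varphi_l\xi_l\;\Big|\;\varphi_l\in\R[[z]]\Big\}.
\]
These infinite sums are admissible operators. As the falling factorials are linearly independent,
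\begin{equation}\label{eq:order}
 \ord\sum_l\varphi_l\xi_l=\min_l\,(\ord\varphi_l+kl).
\end{equation}
In particular the coefficients $\varphi_l$ are unique.
\end{setup}

\begin{lem}\label{lem:N}
\begin{enumerate}
\item[\textup{(a)}] $\cN$ is a Noetherian subring of $\D$.
\item[\textup{(b)}] $P\varphi-\varphi P\in z^{k+1}\cN$ for all $P\in\cN$ and $\varphi\in\R[[z]]$.
\item[\textup{(c)}] Every $g^*$ with $g\in G$ normalises $\cN$. If $g\in G_k$, then $g^*$ is a unit of $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the Leibniz rule, $\xi_lz^j\xi_m-z^j\xi_{l+m}$ is a linear combination of the $z^{j+ki}\xi_{l+m-i}$ with $1\leq i\leq l$. Give $z^j\xi_l$ the degree $j+l$. Since $k\geq2$, the correction terms have degree greater than $j+l+m$. So $\cN$ is a complete filtered ring whose associated graded ring is a polynomial ring in two variables. Such a ring is left and right Noetherian (see \cite{LvO96}).

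(b) Use $\xi_l\varphi-\varphi\xi_l=\sum_{i=1}^l\binom li\varphi^{(i)}z^{(k+1)i}\xi_{l-i}$.

(c) By the proof of (a), each element of $\cN$ is a series in the monomials $z^j\xi_1^l$. Conjugation by $g^*$ is continuous on $\D$. It sends $z$ to $g$ and $\xi_1$ to $(g/z)^{k+1}(g')^{-1}\xi_1$. Hence it sends $z^j\xi_1^l$ to an element of $\cN$ of degree $\geq j+l$, and so it preserves $\cN$. If $g=z+z^{k+1}\varphi$, then Taylor's formula gives $g^*=\sum_l\varphi^l\xi_l/l!$. The same applies to $g^{-1}$.
\end{proof}

The next lemma is a variant of Dedekind's lemma on the independence of automorphisms.

\begin{lem}\label{lem:direct}
If $g_1,\dots,g_t\in G$ are pairwise distinct modulo $G_k$, then the sum $\sum_i\cN g_i^*$ is direct.
\end{lem}

\begin{proof}
Suppose that $\sum_iT_i=0$ with $T_i\in\cN g_i^*$ not all zero. Discarding indices, we may assume that all $T_i$ are non-zero, so that $t\geq2$. For $i\neq j$ put $v_{ij}=\ord(g_i-g_j)\leq k$, and let $s_i=\sum_{j\neq i}v_{ij}$. Renumber so that $s_1$ is minimal.

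The maps $Y_j\colon\D\to\D$, $T\mapsto Tz-g_jT$, commute with each other and with left multiplication by $\R((z))$. For $P\in\cN$ we have
\[
 Y_j(Pg_i^*)=\big((g_i-g_j)P+(Pg_i-g_iP)\big)g_i^* .
\]
By Lemma \ref{lem:N}(b), $Y_i$ maps $\cN g_i^*$ into $z^{k+1}\cN g_i^*$. For $j\neq i$, the map $z^{-v_{ij}}Y_j$ preserves $\cN g_i^*$ and acts as a non-zero real scalar modulo $z\cN g_i^*$.

Put $Y=z^{-s_1}Y_2\cdots Y_t$. For $i\neq1$ it maps $\cN g_i^*$ into $z\cN g_i^*$, because $k+1+s_i-v_{i1}-s_1\geq1$. Therefore $Y^mT_1=-\sum_{i\neq1}Y^mT_i$ has order at least $m$.

On the other hand, write $T_1=z^ePg_1^*$ with $P\in\cN\setminus z\cN$. For some $l$, the coefficient of $\xi_l$ in $P$ does not vanish at $0$. Since $Y$ acts as a non-zero scalar on $\cN g_1^*/z\cN g_1^*$, equation \eqref{eq:order} gives $\ord Y^mT_1\leq e+kl$ for all $m$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:upper}
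Let $V$ be a triangular real representation of $G/G_k$ of dimension $d$. Then $\rk_VM\leq d\,\rk\pi_s(M)$ for every matrix $M$ over $\R[G]$ and every $s\in\Z$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:N} and \ref{lem:direct}, $S=\sum_{g\in G}\cN\pi_0(g)$ is a subring of $\D$ graded by $G/G_k$. Each homogeneous component is a free left $\cN$-module of rank one, and $\pi_s(g)\in\cN\pi_0(g)$.
\medskip

\textbf{Step 1:} \emph{$S$ is a left Ore domain.} We use Tamari's argument \cite{Tam54}. Let $x,y\in S$ be non-zero and supported in a finite set $B\subseteq G/G_k$. Solvable groups are amenable, so there is a finite set $\Phi\subseteq G/G_k$ with $|\Phi B|<2|\Phi|$. On pairs supported in $\Phi$, the map $(a,b)\mapsto ax-by$ is a left $\cN$-linear map $\cN^{2|\Phi|}\to\cN^{|\Phi B|}$. It is not injective, as $\cN$ is Noetherian (see \cite[\S1]{Lam99}). Since $S$ is a domain, this is the Ore condition. Let $K\subseteq\D$ be the division ring of fractions of $S$.
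\medskip

\textbf{Step 2:} \emph{Twisting by $V$.} The grading defines a ring homomorphism
\[
 \Delta\colon S\to\Mat_d(\D),\qquad \Delta(T)=V(g)\,T\quad\text{for }T\in\cN\pi_0(g).
\]
For $x\neq0$ the matrix $\Delta(x)$ is triangular. Each diagonal entry arises from $x$ by multiplying its homogeneous components by non-zero real numbers. So $\Delta(x)$ is invertible, and $\Delta$ extends to $K$.

Let $X=\pi_s(M)$ and $r=\rk X$. This is also the rank over $K$, so $X=X_1X_2$ over $K$, where $X_1$ has $r$ columns. Hence $\rk\Delta(X)\leq dr$. Now $\Delta(X)$ has entries in $\A$, and modulo $z$ it equals
\[
 \sum_g\big(M_g\otimes V(g)\big)\,g'(0)^{-\theta-s}.
\]
At $\theta=-s$ this matrix has rank $\rk_VM$. Thus $\Delta(X)$ has a square submatrix of size $\rk_VM$ which is invertible modulo $z$, and hence invertible. It follows that $\rk_VM\leq dr$.
\end{proof}

\begin{prop}\label{prop:rank}
Let $M$ be a matrix over $\R[G]$. Then $r(M)=\rk\pi_s(M)$ does not depend on $s\in\Z$. For each $s$,
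\[
 \rk_{V_s[a,b)}M=(b-a)\,r(M)+O(1)
\]
uniformly in $a<b$.
\end{prop}

\begin{proof}
Lemma \ref{lem:lower} and Lemma \ref{lem:upper}, with $k=\max(2,b-a)$, give
\[
 (b-a)\rk\pi_s(M)-C\leq\rk_{V_s[a,b)}M\leq(b-a)\rk\pi_{s'}(M)
\]
for all $s,s'$, with $C$ independent of $a$ and $b$. Letting $b-a\to\infty$ yields $\rk\pi_s(M)\leq\rk\pi_{s'}(M)$. Equality follows by symmetry.
\end{proof}

\section{Rigidity of generic surface cycles}\label{sec:rigid}

We now turn a homology into a system of equations and study its linearisation.

\begin{nota}
Let $W_N=V_{-1}[1,N+1)$ be the space of $N$-jets of vector fields vanishing at $0$. The invariant pairing $(\varphi,\psi)\mapsto[z^{-1}](\varphi\psi)$ identifies its dual $W_N^*$ with $V_2[-N-1,-1)$. Since $\pi_{-1}(\ell)z^n=2^{1-n}z^n$, the element $\ell-1$ has rank $N-1$ on both $W_N$ and $W_N^*$.
\end{nota}

\begin{prop}\label{prop:rigid}
Let $(f,g)$ be generic, and let $H\subseteq G$ be a subgroup containing $\ell$. Suppose that $c(f,g)$ is in the image of $H_2(H)$. Then there are $y_1=f,\ y_2=g,\ y_3,\dots,y_m\in G$ and sets $R\subseteq\{1,\dots,m\}^3$ and $J\subseteq\{1,\dots,m\}$ with the following properties.
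\begin{enumerate}
\item[\textup{(a)}] $y_i\circ y_j=y_k$ for $(i,j,k)\in R$, and $y_i\in H$ for $i\in J$.
\item[\textup{(b)}] Every solution $u\in\D^m$ of
\begin{equation}\label{eq:cocycle}
 u_i+\pi_{-1}(y_i)u_j=u_k\quad((i,j,k)\in R),\qquad u_i=0\quad(i\in J)
\end{equation}
satisfies $u_1=u_2=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ be the surface group of genus two, mapped to $G$ by \eqref{eq:surface}, and let $[\Gamma]$ be its fundamental class.
\medskip

\textbf{Step 1:} \emph{A finite system.} Every group is a filtered colimit of finitely presented groups, and homology commutes with such colimits. So there are a finitely presented group $\Pi_0$, a homomorphism $\Pi_0\to H$ and a class $\beta\in H_2(\Pi_0)$ with image $c(f,g)$. For the same reason, $\Gamma*\Pi_0\to G$ factors through a finitely presented group $\Pi$ in which $[\Gamma]$ and $\beta$ become equal.

Choose a presentation of $\Pi$ with generators $x_1,\dots,x_m$ and relations $x_ix_j=x_k$, $(i,j,k)\in R$. Any finite presentation can be put in this form by adding generators for the identity, for inverses and for initial segments of relators. We arrange that $x_1,\dots,x_4$ are the images of the standard generators of $\Gamma$, and that the images of generators of $\Pi_0$ occur among the other $x_i$. Let $J$ consist of their indices together with $4$. Let $y_i\in G$ be the image of $x_i$. Then $(y_1,\dots,y_4)=(f,g,h,\ell)$, and (a) holds.

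For a representation $V$ of $G$, the $1$-cocycles $u\colon\Pi\to V$ correspond, via $u_i=u(x_i)$, to the solutions in $V^m$ of $u_i+y_iu_j=u_k$ for $(i,j,k)\in R$. Let $M$ be the matrix over $\R[G]$ of these equations. Let $M'$ arise from $M$ by adding the equations $u_1=\dots=u_4=0$. The space $Z(V)\subseteq Z^1(\Gamma;V)$ of cocycles pulled back from $\Pi$ has dimension $\rk_VM'-\rk_VM$. By Proposition \ref{prop:rank},
\begin{equation}\label{eq:dual}
 \dim Z(W_N^*)=\dim Z(W_N)+O(1).
\end{equation}

\textbf{Step 2:} \emph{$Z(W_N^*)$ has bounded codimension in $Z^1(\Gamma;W_N^*)$.} Let $\delta\colon\R\to\R$ be a derivation over $\Q$, acting on series coefficientwise. Then
\[
 \delta(x\circ y)=(\delta x)\circ y+(x'\circ y)\,\delta y \qquad(x,y\in G).
\]
Hence $u_\delta(y)=(\delta y)\circ y^{-1}$ is a cocycle of $G$ with values in $(\m^1,\pi_{-1})$, and $u_\delta(\ell)=0$. A derivation can be prescribed freely on an algebraically independent set. As $(f,g)$ is generic, $(u_\delta(f),u_\delta(g))$ takes every value in $\m^2\times\m^2$.

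So the kernel of the map $Z(W_N)\to W_N$, $u\mapsto u_4$, has dimension at least $2(N-1)$. Its image contains the values of the coboundaries, which form the space $(\ell-1)W_N$. Thus $\dim Z(W_N)\geq3N-3$, and \eqref{eq:dual} gives $\dim Z(W_N^*)\geq3N-O(1)$.

The standard presentation of $\Gamma$ gives $\dim Z^1(\Gamma;W_N^*)=3N+\dim H^2(\Gamma;W_N^*)$. By Poincar\'e duality, the last group is the space of coinvariants. It has dimension at most one, since $\ell-1$ has rank $N-1$. This proves the claim.
\medskip

\textbf{Step 3:} \emph{Cup products.} Let $u\in W_N^m$ solve \eqref{eq:cocycle}. It defines a cocycle of $\Pi$ which vanishes on $\Pi_0$. Hence for every $v\in H^1(\Pi;W_N^*)$,
\[
 \langle u\cup v,[\Gamma]\rangle=\langle u\cup v,\beta\rangle=0 .
\]
The pairing $H^1(\Gamma;W_N)\times H^1(\Gamma;W_N^*)\to\R$ is perfect. By Step 2, the classes in $H^1(\Gamma;W_N)$ of all such $u$ therefore form a space of dimension $O(1)$. Moreover $u_4=0$, and the coboundaries of $\Gamma$ with this property form a space of dimension at most one. So $(u_1,u_2)$ ranges over a space of dimension $O(1)$.

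In other words, adding the equations $u_1=u_2=0$ to \eqref{eq:cocycle} raises the rank on $W_N$ by $O(1)$. By Proposition \ref{prop:rank} it does not change the rank over $\D$. This is (b).
\end{proof}

\section{Growth of rigid solutions}

Throughout this section $\alpha\geq2$ is fixed. We work with a class of equations which is closed under differentiation with respect to a parameter.

\begin{defn}
Consider unknowns $y=(y_1,\dots,y_m)\in\R[[z]]^m$, some of which are called \emph{inner} and are required to lie in $G$. A \emph{composition system} is a finite tuple $E$ of polynomials, with coefficients in $\cQ_\alpha$, in the expressions
\[
 y_i^{(l)}\qquad\text{and}\qquad y_i^{(l)}\circ y_j\qquad(l\geq0,\ y_j\text{ inner}).
\]
The variation of $y_i^{(l)}\circ y_j$ in the direction $w$ is $y_j^*\partial^lw_i+(y_i^{(l+1)}\circ y_j)w_j$. So the linearisation $E'(y)$ is a matrix of admissible operators.

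Let $E(y)=0$. The \emph{corank} of this solution is the dimension of the kernel of $E'(y)$ in $\D^m$. The component $y_i$ is \emph{rigid} if $w_i=0$ for all $w$ in this kernel.
\end{defn}

\begin{thm}\label{thm:growth}
A rigid component of a solution of a composition system belongs to $\cQ_\alpha$.
\end{thm}

The theorem follows by induction on the corank from the next two lemmas. The elementary estimates which they use, and the constants $\nu$ and $C_1$, are in Appendix \ref{app}.

\begin{lem}\label{lem:corank0}
If $y$ is a solution of corank zero, then all its components belong to $\cQ_\alpha$.
\end{lem}

\begin{proof}
By \ref{setup:tails} there is a matrix $P=\sum_{|i|\leq d}z^iP_i(\theta)$ with $PE'(y)\in1+z\Mat(\A)$. Let $y_{<n}$ be the truncation of $y$ below degree $n$. By Lemma \ref{lem:taylor},
\[
 E(y_{<n})\equiv-E'(y)(y-y_{<n})\pmod{\m^{2n-\nu}}.
\]
Applying $P$ gives $[z^n]y=-[z^n]\,PE(y_{<n})$ for large $n$. The entries of the $P_i$ grow at most exponentially. So, in the maximum norm,
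\begin{equation}\label{eq:recursion}
 \|[z^n]y\|\leq C^n\max_{j\leq n+d}\|[z^j]E(y_{<n})\|\qquad(n\geq n_0)
\end{equation}
for suitable $C$ and $n_0$. Put $b=d+C_1$ and enlarge $n_0$ so that $n_0\geq2b+5$.

The coefficient series of $E$ lie in $\cQ_\alpha$. Hence, for all large $K$, each of their Taylor coefficients of index $i\geq n_0$ is at most $e^{K(i-b-3)^\alpha}$ in modulus. We prove by induction that, for large $K$,
\begin{equation}\label{eq:induction}
 \|[z^n]y\|\leq e^{K(n-1)^\alpha}\qquad(n\geq n_0).
\end{equation}

Let $n\geq n_0$ and $j\leq n+d$. Consider one of the products which make up $[z^j]E(y_{<n})$ according to Lemma \ref{lem:count}. Call a factor \emph{large} if its index is at least $n_0$. The indices $n_i$ of the large factors satisfy $\sum_i(n_i-1)\leq n+b$. We claim that the product of the large factors is at most $e^{K(n-2)^\alpha}$ in modulus.

This is clear if there is no large factor. A single large factor is either a coefficient of $y$ of index at most $n-1$, or a coefficient of a coefficient series of $E$ of index at most $n+b+1$. The claim holds in both cases. If there are at least two large factors, then each satisfies $n_i-1\leq n+b-(n_0-1)\leq n-b-4$. Since $\alpha\geq2$,
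\[
 \sum_i(n_i-1)^\alpha\leq(n-2)^{\alpha-2}(n-b-4)(n+b)\leq(n-2)^\alpha .
\]
Each large factor is bounded by $e^{K(n_i-1)^\alpha}$, so the claim follows again.

The other factors are bounded independently of $n$ and $K$. Thus Lemma \ref{lem:count} and \eqref{eq:recursion} give $\|[z^n]y\|\leq C_2^ne^{K(n-2)^\alpha}$, with $C_2$ independent of $n$ and $K$. As $(n-1)^\alpha-(n-2)^\alpha\geq n$, we obtain \eqref{eq:induction} provided that $K\geq\log C_2$.
\end{proof}

\begin{lem}\label{lem:deflation}
Let $y$ be a solution of corank $\kappa\geq1$ whose component $y_1$ is rigid. Then the series $y_1$ is a rigid component of a solution of corank less than $\kappa$ of another composition system.
\end{lem}

\begin{proof}
Put $r=m-\kappa$. Keep $r$ equations whose rows in $E'(y)$ are independent and discard the others. This does not change the kernel. Choose $r$ independent columns. By rigidity they include the first one. After reordering, we write $y=(x,t)$, where $x$ has $r$ components and $x_1=y_1$, and $E'=(E_x,E_t)$ with $E_x(y)$ invertible over $\D$. Rigidity says that
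\begin{equation}\label{eq:firstrow}
 \text{the first row of }E_x(y)^{-1}E_t(y)\text{ is zero.}
\end{equation}

\textbf{Step 1:} \emph{An implicit function.} Choose a matrix $P$ of finite symbols, of order $\geq-d$ with $d\geq0$, such that $PE_x(y)\in1+z\Mat_r(\A)$. Put $e=\nu+d$. As $P$ is invertible over $\D$, there is a matrix $P'$ of finite symbols with $P'P\in1+z\Mat_r(\A)$. So $P$ is injective on tuples of sufficiently high order. Fix $n_0\geq e+2$ such that $P$ is injective on $(\m^{n_0-\nu})^r$ and no denominator of $P$ has a zero $\geq n_0-\nu$. Write $\cR=\cR(n_0)$ and
\[
 F(u,\tau)=P\,E(x+u,\,t+z^e\tau),\qquad u\in(\m^{n_0})^r,\quad\tau\in(\m^{n_0})^\kappa .
\]
By \ref{setup:tails} and Lemma \ref{lem:taylor}(a), the partial derivatives at every point $(u,\tau)$ satisfy
\begin{equation}\label{eq:partials}
 F_u=PE_x\in1+z\Mat_r(\cR),\qquad F_\tau=PE_tz^e\in\Mat_{r\times\kappa}(\cR).
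\end{equation}
We have $F(0,0)=0$. By Lemma \ref{lem:taylor}(b), $u\mapsto u-F(u,\tau)$ is therefore a strict $z$-adic contraction of $(\m^{n_0})^r$, and it is $1$-Lipschitz in $\tau$. Its fixed point $u(\tau)$ depends continuously on $\tau$, and $u(0)=0$. By the injectivity of $P$,
\[
 E(x+u(\tau),\,t+z^e\tau)=0 .
\]
Each coefficient of the fixed point is reached after a bounded number of iterations. So for fixed $\tau$ the coefficients of $u(\varepsilon\tau)$ are polynomials in $\varepsilon\in\R$.
\medskip

\textbf{Step 2:} \emph{The case where $u_1(\tau)=0$ for all tuples of polynomials $\tau$.} By continuity, $u_1(\tau)=0$ for all $\tau$. Choose $\tau$ so that $t^\circ=t+z^e\tau$ is a tuple of polynomials. Add to $E$ the equations which set the last $\kappa$ unknowns equal to $t^\circ$. The new system has the solution $(x+u(\tau),t^\circ)$, with first component $y_1$. By \eqref{eq:partials}, $E_x$ is invertible at this point. So the corank is zero.
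\medskip

\textbf{Step 3:} \emph{The case where $u_1(\tau)\neq0$ for some tuple of polynomials $\tau$.} Write
\[
 x(\varepsilon)=x+u(\varepsilon\tau)=\sum_{i\geq0}\varepsilon^ix^{[i]},
\]
and let $p\geq1$ be minimal with $x_1^{[p]}\neq0$. Let $E_x(\varepsilon)$ and $E_t(\varepsilon)$ be the partial derivatives at $(x(\varepsilon),t+\varepsilon z^e\tau)$. The coefficients of their symbols lie in $\cE[\varepsilon]$. By \eqref{eq:partials}, along this curve we can expand
\[
 \Theta(\varepsilon)=-F_u^{-1}F_\tau=\sum_{i\geq0}\varepsilon^i\Theta_i,
 \qquad\Theta_i\in\Mat_{r\times\kappa}(\cR).
\]
As a matrix over $\D[[\varepsilon]]$, this is $-E_x(\varepsilon)^{-1}E_t(\varepsilon)z^e$. Differentiating $F(u(\varepsilon\tau),\varepsilon\tau)=0$ with respect to $\varepsilon$ gives
\[
 p\,x^{[p]}=\Theta_{p-1}\tau .
\]
So the first row of $\Theta_{p-1}$ is non-zero over $\cR$. It is then non-zero over $\D$, because $\cR\to\A$ is injective. The first row of $\Theta_0$ vanishes by \eqref{eq:firstrow}. Hence $p\geq2$, and $x_1^{[p-1]}=0$ by minimality.

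Now take unknowns $X^{[0]},\dots,X^{[p-1]},T$ and the equations
\begin{equation}\label{eq:deflated}
 E\Big(\sum_{i<p}\varepsilon^iX^{[i]},\,T+\varepsilon z^e\tau\Big)\equiv0\pmod{\varepsilon^p},
 \qquad X_1^{[p-1]}=0 .
\end{equation}
Expand in $\varepsilon$ by Taylor's formula. Since $\tau$ consists of polynomials, we obtain a composition system, whose inner unknowns are among the components of $(X^{[0]},T)$. It has the solution $(x^{[0]},\dots,x^{[p-1]},t)$, and $x_1^{[0]}=y_1$.

A vector $(w^{[0]},\dots,w^{[p-1]},w)$ lies in the kernel of the linearisation of \eqref{eq:deflated} if and only if
\[
 E_x(\varepsilon)\sum_{i<p}\varepsilon^iw^{[i]}+E_t(\varepsilon)w\equiv0\pmod{\varepsilon^p}
 \qquad\text{and}\qquad w_1^{[p-1]}=0 .
\]
The first condition says that $w^{[i]}=\Theta_iz^{-e}w$ for all $i<p$. The second is then a non-trivial linear condition on $w\in\D^\kappa$. So the corank is $\kappa-1$. Finally $w_1^{[0]}=0$ on the kernel, so $y_1$ is still rigid.
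\end{proof}

This completes the proof of Theorem \ref{thm:growth}.

\begin{cor}\label{cor:group}
The set $G^\alpha$ is a subgroup of $G$. If $f,g\in G^\alpha$ are tangent to the identity, then the series $h$ in \eqref{eq:surface} belongs to $G^\alpha$.
\end{cor}

\begin{proof}
Let $\varphi,\psi\in G^\alpha$. The systems
\[
 y_1=y_2\circ y_3,\ y_2=\varphi,\ y_3=\psi
 \qquad\text{and}\qquad
 y_1\circ y_2=z,\ y_2=\varphi
\]
have corank zero at their solutions. So $\varphi\circ\psi$ and $\varphi^{-1}$ lie in $G^\alpha$. The series $h$ is the first component of a solution of
\[
 y_1\circ y_2=y_3\circ y_1,\qquad y_2=\ell,\qquad y_3=[g,f]\ell .
\]
The derivative of the first equation with respect to $y_1$ has leading term $2^\theta-2\neq0$. So the corank is again zero.
\end{proof}

\begin{rem}
Theorem \ref{thm:growth} fails for exponents $\alpha<2$. Indeed, the equation $y(z)=z+z\,y(2z)$ has the rigid solution $\sum_{n\geq1}2^{n(n-1)/2}z^n$.
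\end{rem}

\section{The inclusion is not surjective on second homology}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem B]
If $f,g\in G^\alpha$, then the representation \eqref{eq:surface} takes values in $G^\alpha$ by Corollary \ref{cor:group}. So $c(f,g)$ comes from $H_2(G^\alpha)$.

Conversely, suppose that $c(f,g)$ comes from $H_2(G^\alpha)$. Apply Proposition \ref{prop:rigid} with $H=G^\alpha$. The resulting tuple $y$ solves the composition system
\[
 Y_i\circ Y_j=Y_k\quad((i,j,k)\in R),\qquad Y_i=y_i\quad(i\in J).
\]
Let $w\in\D^m$ be in the kernel of its linearisation, and write $w_i=y_i^*u_i$. For $(i,j,k)\in R$ we have $y_j^*y_i^*=y_k^*$ and $\pi_{-1}(y_i)=(y_i^*)^{-1}y_i'$. Therefore
\[
 0=y_j^*w_i+(y_i'\circ y_j)w_j-w_k=y_k^*\big(u_i+\pi_{-1}(y_i)u_j-u_k\big).
\]
Also $u_i=0$ for $i\in J$. So $u$ solves \eqref{eq:cocycle}, and hence $w_1=w_2=0$. Thus $f$ and $g$ are rigid components. By Theorem \ref{thm:growth} they belong to $\cQ_\alpha$.
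\end{proof}

\begin{proof}[Proof of Theorem A]
Let $p_n$ be the $n$th prime. For $\gamma>2$ put
\begin{equation}\label{eq:example}
 f_\gamma=z+\sum_{n\geq2}\exp\big(\lfloor n^\gamma\rfloor+\sqrt{p_{2n}}\big)z^n,
 \qquad
 g=z+\sum_{n\geq2}\exp\big(-\sqrt{p_{2n+1}}\big)z^n .
\end{equation}
For fixed $\gamma$, the exponents are algebraic numbers which are linearly independent over $\Q$. By the Lindemann--Weierstrass theorem their exponentials are algebraically independent. So $(f_\gamma,g)$ is generic. The series $g$ converges. Since $\sqrt{p_{2n}}=O(n)$, we have $f_\gamma\in\cQ_\alpha$ if and only if $\alpha\geq\gamma$.

Let $I_\alpha$ be the image of $H_2(G^\alpha)$ in $H_2(G)$. By Theorem B, $c(f_\gamma,g)\in I_\alpha$ if and only if $\alpha\geq\gamma$. Suppose that a non-trivial linear combination of these classes lies in $I_2$. Then the class with the largest index $\gamma$ occurring in it lies in $I_\alpha$ for some $\alpha<\gamma$, which is impossible. So the classes $c(f_\gamma,g)$, $\gamma>2$, are linearly independent modulo $I_2$, and $I_2$ contains the image of $H_2(G^\omega)$. The dimension cannot exceed $2^{\aleph_0}$, which is the cardinality of $G$.
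\end{proof}

\begin{proof}[Proof of Theorem C]
Taylor expansion at $0$ maps $G^{\mathrm{sm}}$ and $\Diff^\infty_+[0,1]$ to $G$, and their analytic subgroups to $G^\omega$. All these groups have cardinality $2^{\aleph_0}$. By the proof of Theorem A, it suffices to lift each class $c(f,g)$ to the two smooth groups.

By Borel's lemma, $f$ and $g$ are the Taylor series of smooth germs $\tilde f$ and $\tilde g$. A smooth germ with derivative $2$ at $0$ is smoothly conjugate to $\ell$ by Sternberg's theorem \cite{Ste57}. So there is $\tilde h\in G^{\mathrm{sm}}$, tangent to the identity, with $[\tilde f,\tilde g][\tilde h,\ell]=1$. By uniqueness its Taylor series is $h$. This lifts $c(f,g)$ to $H_2(G^{\mathrm{sm}})$.

Extend the restrictions of these four germs to $z\geq0$ to smooth diffeomorphisms of $[0,1]$ which are the identity near $1$. The product of the two commutators then has compact support in $(0,1)$. The group of compactly supported smooth diffeomorphisms of $(0,1)$ is perfect \cite{Thu74}. Adding handles with holonomy in this group, we obtain a representation of a closed surface group in $\Diff^\infty_+[0,1]$. Its Taylor expansion at $0$ is the composite of \eqref{eq:surface} with the degree one map which collapses the new handles. So its fundamental class maps to $c(f,g)$.
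\end{proof}

\begin{rem}
The proof of Theorem A applies to every subgroup of $G^2$ in place of $G^\omega$, and in particular to the Gevrey subgroups. We make no claim about the kernel of $H_2(G^\omega)\to H_2(G)$, about higher degrees, or about complex germs. For complex multipliers, small divisors would invalidate the estimate \eqref{eq:recursion}.
\end{rem}

\appendix
\section{Estimates for composition systems}\label{app}

Let $E$ be a composition system in $m$ unknowns which involves derivatives of order at most $L$. Put $\nu=2L+1$.

\begin{lem}\label{lem:taylor}
Let $y\in\R[[z]]^m$ have its inner components in $G$, and let $\eta\in(\m^n)^m$ with $n\geq2$.
\begin{enumerate}
\item[\textup{(a)}] The entries of $E'(y)$ have order $\geq-\nu$, and those of $E'(y+\eta)-E'(y)$ have order $\geq n-\nu$.
\item[\textup{(b)}] Coefficientwise, $E(y+\eta)-E(y)=\int_0^1E'(y+\varepsilon\eta)\eta\,d\varepsilon$. In particular, $E(y+\eta)\equiv E(y)+E'(y)\eta$ modulo $\m^{2n-\nu}$.
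\end{enumerate}
\end{lem}

\begin{proof}
(a) The entries are finite sums of terms $A(y)\partial^l$ and $A(y)y_j^*\partial^l$ with $l\leq L$. Here $A(y)$ is a polynomial over $\R[[z]]$ in the expressions $y_i^{(l')}$ and $y_i^{(l')}\circ y_{j'}$ with $l'\leq L+1$. The assertions follow from
\[
 \ord\partial^l=-l,\qquad
 \ord\big(A(y+\eta)-A(y)\big)\geq n-L-1,\qquad
 \ord\big((y_j+\eta_j)^*-y_j^*\big)\geq n-1 .
\]

(b) The coefficients of $E(y+\varepsilon\eta)$ are polynomials in $\varepsilon$, and its derivative is $E'(y+\varepsilon\eta)\eta$. Integrate and use (a).
\end{proof}

\begin{lem}\label{lem:count}
There is an integer $C_1\geq1$, depending only on $E$, with the following property. For each $j\geq0$, every component of $[z^j]E(y)$ is a sum of at most $C_1^{j+1}$ products, counted with multiplicity. Each product has at most $C_1(j+1)$ factors. Each factor is a Taylor coefficient of an unknown or of a coefficient series of $E$, and the indices $n_i$ of the factors satisfy
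\[
 \sum_i\max(n_i-1,0)\leq j+C_1 .
\]
\end{lem}

\begin{proof}
Expand $E(y)$ completely. To count the products, substitute $z/(1-z)$ for each inner unknown, and $1/(1-z)$ for each other unknown and each coefficient series. The result is a convergent series whose $j$th coefficient is the number in question.

A product occurring in $y_a^{(l)}\circ y_b$ consists of a coefficient $[z^n]y_a$ with $n\geq l$ and of $n-l$ coefficients of $y_b$ with positive indices. If it contributes to $z^{j'}$, then these positive indices add up to $j'$. So there are at most $j'+1$ factors, and their contribution to the displayed sum is
\[
 \max(n-1,0)+j'-(n-l)\leq j'+L .
\]
The same two bounds hold for $y_a^{(l)}$ and for a coefficient series. Each term of $E$ is a product of a bounded number of such expressions, whose degrees $j'$ add up to $j$.
\end{proof}

\end{document}
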